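\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cdeg}{\operatorname{cdeg}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Curves of bounded topology on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Coolidge--Nagata conjecture, now a theorem of Koras and Palka, a plane curve homeomorphic to a sphere is Cremona equivalent to a line. We study the corresponding finiteness problem for arbitrary topological types. We prove that an integral curve on a rational surface, unless it is a Halphen curve, is Cremona equivalent to a plane curve whose degree is at most quadratic in the Euler number of the complement. We then estimate the number of moduli of the resulting finitely many families. As a consequence, a general curve of genus at least $31$ admits no injective morphism to the projective plane.
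\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:introduction}

All varieties are defined over $\mathbb C$.

The topology of an integral plane curve does not bound its degree. For example, the closure of $y=x^d$ is homeomorphic to a sphere for every $d$. These particular curves can be straightened by Cremona transformations. The Coolidge--Nagata conjecture, proved by Koras and Palka \cite{KP17}, states that the same is true of every plane curve homeomorphic to a sphere.

For other topological types, the logarithmic Bogomolov--Miyaoka--Yau inequality gives several restrictions; see \cite{MS89,OZ95,Ton05}. Orevkov and Zaidenberg \cite{OZ95} bound the degree in terms of the Euler number and the largest multiplicity of a point. Tono \cite{Ton05} bounds the number of cusps of a cuspidal curve in terms of its genus, and Hao \cite{Hao19} bounds the negativity of curves of given genus on a given surface. In a different direction, curves on rational surfaces have been classified by means of their adjoint linear systems; see \cite{MKM82,Iit99,CC10}. We ask whether topology alone bounds a curve up to Cremona transformations, with no restriction on multiplicities.

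To state the answer, call $(S,C)$ a \emph{pair} if $S$ is a smooth projective rational surface and $C\subset S$ is an integral curve. Two pairs are \emph{Cremona equivalent} if a birational map of the surfaces induces a birational map of the curves. Set
\[
 \cdeg(S,C)\coloneqq\min\{\deg C'\mid (\Pp^2,C')\text{ is Cremona equivalent to }(S,C)\}.
\]
Let $e(S,C)$ be the topological Euler number of $S\setminus C$. If $C$ has geometric genus $g$ and $r_p$ branches at $p$, then
\begin{equation}\label{eq:euler}
 e(S,C)=\rho(S)+b_1(C)=\rho(S)+2g+\sum_{p\in C}(r_p-1).
\end{equation}
We say that $C$ is a \emph{Halphen curve} if $(S,C)$ is Cremona equivalent to a pair $(Y,C')$ with $K_Y^2=0$ and $C'\in|-mK_Y|$ for some $m\geq2$. Such a curve has geometric genus at most one.

\begin{theorem}\label{thm:bounded}
Let $(S,C)$ be a pair. Then either $C$ is a Halphen curve, or
\[
 \cdeg(S,C)\leq50\bigl(3e(S,C)+5\bigr)^2.
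\]
\end{theorem}

Thus plane curves of genus at least two with a fixed homeomorphism type form finitely many families up to Cremona transformations. Taking for $S$ an embedded resolution, we get the same conclusion for plane curves of fixed genus at least two with a bounded number of singular points, infinitely near ones included. Halphen curves are a real exception to the theorem; see Remark~\ref{rmk:halphen}.

The next result is a quantitative complement to Theorem~\ref{thm:bounded}. It shows how large $e(S,C)$ must be before one of these families can dominate the moduli space $\MM_g$. We write $\vol(S,C)$ for the volume of $K_X+\Gamma$, where $X\to S$ is a sequence of blow-ups such that the strict transform $\Gamma$ of $C$ is smooth.

\begin{theorem}\label{thm:general}
For every $g\geq12$, there is a nonempty Zariski open subset $U_g\subset\MM_g$ with the following property. If $(S,C)$ is a pair and the normalization of $C$ belongs to $U_g$, then
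\[
 3e(S,C)\geq\vol(S,C)\geq\frac{2g^2-6g+9}{9}.
\]
\end{theorem}

The bound on the volume is attained whenever $3$ divides $g$, and the bound on $e(S,C)$ has the correct order of growth; see Remark~\ref{rmk:sharp}.

Theorem~\ref{thm:general} applies to an old question: does every smooth projective curve admit an injective morphism to $\Pp^2$? Equivalently, does it have a plane model all of whose singularities are unibranch? Piene \cite{Pie81} studied when such a model is obtained by projecting a given space curve. The question for arbitrary linear series is discussed in \cite{BV20,Gor19}. Its difficulty is that neither the degree of the model nor the multiplicities of its cusps are bounded in terms of the genus. Let
\[
 \II_g\coloneqq\{[\Gamma]\in\MM_g\mid\text{there is an injective morphism }\Gamma\to\Pp^2\},
\]
and let $\overline{\II}_g$ be its Zariski closure in $\MM_g$.

\begin{theorem}\label{thm:injective}
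A general curve of genus $g\geq31$ admits no injective morphism to $\Pp^2$. Moreover, for every $g\geq2$,
\[
 2g-1\leq\dim\overline{\II}_g\leq2g+69.
\]
\end{theorem}

Since the first assertion holds on a Zariski open set, there are such curves over $\overline{\Qq}$. We make no claim that the numbers $31$ and $69$ are optimal.

The examples in Remark~\ref{rmk:halphen} lie on surfaces of Picard number ten. They leave open the following question, which has a positive answer for $b_1(C)=0$ by \cite{KP17}.

\begin{question}
Is $\cdeg(\Pp^2,C)$ bounded in terms of $b_1(C)$ also for Halphen curves $C\subset\Pp^2$?
\end{question}

The paper is arranged as follows. Section~\ref{sec:preliminaries} sets up notation and states the three known theorems on which the proofs rest. Section~\ref{sec:bounded} bounds the volume by the Euler number, passes to a model with small multiplicities, and proves Theorem~\ref{thm:bounded}. Section~\ref{sec:moduli} counts the moduli of these models and proves Theorem~\ref{thm:general}. Theorem~\ref{thm:injective} is proved in Section~\ref{sec:injective}.

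\section{Preliminaries}\label{sec:preliminaries}

We follow \cite{KM98} for singularities and the minimal model program. The topological Euler number of a variety $V$ is denoted by $e(V)$. On the Hirzebruch surface $\Ff_n$, we write $F$ for a fiber and $\Sigma$ for a section with $\Sigma^2=-n$. Hence
\[
 K_{\Ff_n}^2=8,\qquad K_{\Ff_n}\cdot F=-2,\qquad K_{\Ff_n}\cdot\Sigma=n-2.
\]
If $L$ is a pseudo-effective divisor on a smooth projective surface, with Zariski decomposition $L=P+N$, then
\begin{equation}\label{eq:square-volume}
 L^2=P^2+N^2\leq P^2=\vol(L).
\end{equation}

Let $(X,\Gamma)$ be a pair with $\Gamma$ smooth. If $\pi\colon X'\to X$ is the blow-up of a point $p$, with exceptional curve $E$, then the strict transform $\Gamma'$ satisfies
\[
 \Gamma'+tK_{X'}=\pi^*(\Gamma+tK_X)+(t-\operatorname{mult}_p\Gamma)E.
\]
The last coefficient is nonnegative for $t\geq1$. Two Cremona equivalent pairs with smooth curves have a common iterated blow-up. Therefore, for $t\geq1$, the volume and the pseudo-effectivity of $\Gamma+tK_X$ depend only on the Cremona equivalence class. In particular, $\vol(S,C)$ is well defined and is a Cremona invariant.

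We use the Bogomolov--Miyaoka--Yau inequality in the following form.

\begin{theorem}[{\cite{KNS89}, \cite[Chapter~10]{Kol92}, \cite{Lan03}}]\label{thm:bmy}
Let $Y$ be a normal projective surface and let $\Delta$ be a reduced divisor, possibly zero. Suppose that $(Y,\Delta)$ is dlt and $K_Y+\Delta$ is nef and big. Then
\[
 (K_Y+\Delta)^2\leq3\Bigl(e(Y\setminus\Delta)-\sum_y\bigl(1-|G_y|^{-1}\bigr)\Bigr)\leq3e(Y\setminus\Delta),
\]
where $y$ runs over the singular points of $Y\setminus\Delta$ and $G_y$ is the local fundamental group.
\end{theorem}

The second result bounds families of curves of given geometric genus.

\begin{theorem}[{\cite{AC81}; see also \cite[\S2]{DS17}}]\label{thm:equigeneric}
Let $Y$ be a smooth projective surface. Let $V$ be an irreducible locally closed subvariety of its Hilbert scheme, parametrizing integral curves of geometric genus $g$. Let $f\colon\Gamma\to Y$ be the normalization of a general member, and let $N$ be the quotient of $f^*T_Y/T_\Gamma$ by its torsion. Then $\dim V\leq h^0(\Gamma,N)$.
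\end{theorem}

If the members $C$ of $V$ satisfy $-K_Y\cdot C=\delta$, then $\deg N\leq2g-2+\delta$. A special line bundle has at most $g$ independent sections, and a nonspecial one has exactly $\deg N-g+1$. Hence
\begin{equation}\label{eq:equigeneric}
 \dim V\leq\max\{g,\ g-1+\delta\}.
\end{equation}

The third result is the nonexistence part of the Brill--Noether theorem, for pencils and nets.

\begin{theorem}[{\cite{GH80}}]\label{thm:brill-noether}
There is a nonempty Zariski open subset of $\MM_g$ whose curves carry no $g^1_d$ with $d<g/2+1$ and no $g^2_d$ with $d<2g/3+2$.
\end{theorem}

\section{Curves of bounded Cremona degree}\label{sec:bounded}

\subsection{A topological bound for the volume}

The number $e(S,C)$ is not a Cremona invariant. We use it only to bound the volume, after which we are free to change the model.

\begin{proposition}\label{prop:volume}
Let $(S,C)$ be a pair. Then $\vol(S,C)\leq3e(S,C)+3$. If $C$ has positive geometric genus, then $\vol(S,C)\leq3e(S,C)$.
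\end{proposition}

\begin{proof}
Let $X\to S$ be a log resolution of $C$ which is an isomorphism over $S\setminus C$. Let $D$ be the reduced total transform of $C$ and $\Gamma$ its strict transform. Then $D$ is connected, $e(X\setminus D)=e(S,C)$, and
\[
 \vol(S,C)=\vol(K_X+\Gamma)\leq\vol(K_X+D).
\]
Since $e(S,C)>0$ by \eqref{eq:euler}, we may assume that $K_X+D$ is big. Run a $(K_X+D)$-minimal model program
\[
 (X,D)=(X_0,D_0)\to(X_1,D_1)\to\cdots\to(X_l,D_l)=(Y,\Delta).
\]
Each $(X_i,D_i)$ is dlt and each $D_i$ is connected or empty. The divisor $K_Y+\Delta$ is nef and big, with $(K_Y+\Delta)^2=\vol(K_X+D)$. The map $X_i\to X_{i+1}$ contracts one irreducible curve $E$. Since both surfaces have rational singularities, $E\simeq\Pp^1$.

We follow the Euler number of the complement of the boundary. Suppose that $E\not\subset D_i$. The non-klt locus of $(X_i,D_i)$ is $D_i$, so $E\cap D_i$ consists of at most one point by the connectedness theorem \cite[Corollary~5.49]{KM98}. If it is one point, the complement loses a copy of $\Aa^1$. If it is empty, a copy of $\Pp^1$ is replaced by a point. In both cases the Euler number drops by one.

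Suppose that $E\subset D_i$. If $E\neq D_i$, then $E$ meets another component of $D_i$, and the complement does not change. If $E=D_i$, the complement gains a point. This last case occurs at most once. It does not occur if $\Gamma$ has positive genus, because $\Gamma$ is then never contracted.

Hence $e(Y\setminus\Delta)\leq e(S,C)+1$, and $e(Y\setminus\Delta)\leq e(S,C)$ in positive genus. Theorem~\ref{thm:bmy} gives both assertions.
\end{proof}

\subsection{Standard models}

The following models are a version of Iitaka's $\sharp$-minimal models \cite{Iit99}; see also \cite{MKM82,CC10}. We include a proof of their existence.

\begin{definition}\label{def:standard}
A pair $(S_0,C_0)$ is \emph{standard} if there are rational numbers $\mu\geq1$ and $c\geq0$ such that every point of $C_0$ has multiplicity at most $\mu$, and one of the following holds:
\begin{enumerate}
\item $S_0=\Pp^2$, $\deg C_0=3\mu$ and $c=0$;
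\item $S_0=\Ff_n$ and $C_0\equiv-\mu K_{S_0}+cF$.
\end{enumerate}
\end{definition}

In case (1), we read $cF$ as zero. In case (2), we have
\begin{equation}\label{eq:mu-c}
 2\mu=C_0\cdot F,\qquad c=C_0\cdot\Sigma+\mu(n-2).
\end{equation}

\begin{lemma}\label{lem:standard}
Every pair is Cremona equivalent either to a line in $\Pp^2$ or to a standard pair.
\end{lemma}

\begin{proof}
Choose a birational map $S\dashrightarrow\Pp^2$. Suppose that it contracts $C$. Then $C$ is the last exceptional curve in some sequence of point blow-ups of $\Pp^2$, up to Cremona equivalence. By induction, an iterated blow-up of $\Pp^2$ is covered by open sets isomorphic to $\Aa^2$. The exceptional curve of the blow-up of $\Aa^2$ at a point is a coordinate axis in an affine chart. Thus $(S,C)$ is Cremona equivalent to a line.

Otherwise $(S,C)$ is Cremona equivalent to a plane curve, and hence to a pair of the form $(\Ff_n,C')$. Let $\sigma$ be the minimum of $C'\cdot F$ over all such pairs, where both rulings of $\Ff_0$ are allowed. If $\sigma\leq1$, then $C'$ is a fiber or a section, and again it is Cremona equivalent to a line.

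Assume that $\sigma\geq2$. Among the pairs with $C'\cdot F=\sigma$, choose one for which the arithmetic genus of $C'$ is minimal. An elementary transformation at a point of multiplicity $m$ preserves $\sigma$ and changes the arithmetic genus by $\binom{\sigma-m}{2}-\binom m2$. This is negative for $m>\sigma/2$. Therefore all multiplicities are at most $\sigma/2$.

Put $\mu=\sigma/2$. Then $C'+\mu K_{\Ff_n}\equiv cF$, where $c=C'\cdot\Sigma+\mu(n-2)$. If $c\geq0$, the pair is standard. This is the case for $n\geq2$ because $C'\neq\Sigma$, and for $n=0$ by the minimality of $\sigma$.

There remains the case where $n=1$ and $m_0\coloneqq C'\cdot\Sigma<\sigma/2$. Contracting $\Sigma$ gives a plane curve of degree $d=\sigma+m_0>3m_0$. Projection from a point of multiplicity $m$ on this curve shows that $d-m\geq\sigma$. Hence $m\leq m_0<d/3$, and the plane curve is standard.
\end{proof}

We fix the following notation for a standard pair $(S_0,C_0)$ of geometric genus $g$. Blow up a point of maximal multiplicity repeatedly, until the strict transform $\Gamma$ of $C_0$ is smooth. Let $\pi\colon X\to S_0$ be the composition, let $E_1,\ldots,E_r$ be the total transforms of the exceptional curves, and let
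\[
 \mu\geq m_1\geq m_2\geq\cdots\geq m_r\geq2
\]
be the multiplicities. The \emph{type} of the standard pair consists of $S_0$, the class of $C_0$, and the sequence $(m_j)$. Put
\[
 k\coloneqq K_{S_0}^2\in\{8,9\},\qquad\nu\coloneqq\mu-1,\qquad x_j\coloneqq m_j-1,
\]
so that $1\leq x_j\leq\nu$. Note that $k\nu$ and $2c$ are integers. We have
\[
 K_X+\Gamma\equiv\pi^*(-\nu K_{S_0}+cF)-\sum_jx_jE_j.
\]
Consequently,
\begin{align}
 z&\coloneqq(K_X+\Gamma)^2=k\nu^2+4c\nu-\sum_jx_j^2,\label{eq:z}\\
 w&\coloneqq K_X\cdot(K_X+\Gamma)=\sum_jx_j-k\nu-2c,\label{eq:w}
\end{align}
and adjunction gives
\begin{equation}\label{eq:adjunction}
 z-w=2g-2.
\end{equation}

The class
\begin{equation}\label{eq:effective}
 \Gamma+\mu K_X\equiv\pi^*(cF)+\sum_j(\mu-m_j)E_j
\end{equation}
is pseudo-effective. Since $\mu(K_X+\Gamma)=(\Gamma+\mu K_X)+\nu\Gamma$, the class $K_X+\Gamma$ is pseudo-effective too. By \eqref{eq:square-volume},
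\begin{equation}\label{eq:z-volume}
 z\leq\vol(S_0,C_0).
\end{equation}

\subsection{Boundedness of standard models}

Estimates for $\sharp$-minimal models in terms of birational invariants go back to Iitaka; see \cite{Iit99}. We need one in terms of $z$ and $g$.

\begin{proposition}\label{prop:bounded}
Let $(S_0,C_0)$ be a standard pair such that $C_0$ is not a Halphen curve. Let $W\geq\max\{z+2,g,1\}$. Then
\[
 c\leq W,\qquad\nu\leq8W^2+\frac W2.
\]
In particular, for fixed $g\geq2$, only finitely many types have $z$ below a given bound.
\end{proposition}

\begin{proof}
If $\nu<1$, then $r=0$, and \eqref{eq:z}--\eqref{eq:adjunction} give $2g-2\geq2c$. Both inequalities follow. We assume from now on that $\nu\geq1$.

\medskip
\noindent
\textit{Step 1: each $x_j$ is close to $0$ or to $\nu$.}

By \eqref{eq:z} and \eqref{eq:w},
\begin{equation}\label{eq:basic}
 2c+\sum_j\frac{x_j(\nu-x_j)}{\nu}=w+\frac z\nu.
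\end{equation}
Every term on the left is nonnegative. We have $z/\nu\leq W$, and $w\leq W$ by \eqref{eq:adjunction}. Hence $|w|\leq W$, and both sides of \eqref{eq:basic} are at most $2W$. Put $y_j\coloneqq\min\{x_j,\nu-x_j\}$. Since $x_j(\nu-x_j)/\nu\geq y_j/2$, we obtain
\begin{equation}\label{eq:y}
 4c+\sum_jy_j\leq4W.
\end{equation}
In particular, $c\leq W$. To bound $\nu$, we may assume that $\nu>5W$.

\medskip
\noindent
\textit{Step 2: exactly $k$ of the $x_j$ are close to $\nu$.}

Let $s$ be the number of indices with $x_j>\nu/2$. Then \eqref{eq:w} reads
\[
 (s-k)\nu=w+2c+\sum_{j\leq s}y_j-\sum_{j>s}y_j.
\]
By \eqref{eq:y}, the right side has absolute value at most $5W<\nu$. Thus $s=k$.

\medskip
\noindent
\textit{Step 3: the bound on $\nu$.}

Put
\[
 \theta\coloneqq2c+\sum_{j\leq k}y_j=2c+k\nu-\sum_{j\leq k}x_j.
\]
This is a nonnegative integer. By Step~2, equation \eqref{eq:z} becomes $z=2\nu\theta-\sum_jy_j^2$. Hence
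\[
 2\nu\theta\leq W+16W^2,
\]
which is the required bound if $\theta\geq1$.

If $\theta=0$, then $c=0$ and $m_1=\cdots=m_k=\mu$. After the first $k$ blow-ups we reach a surface $Y$ with $K_Y^2=0$, on which the strict transform of $C_0$ is numerically equivalent to $-\mu K_Y$. As $Y$ is rational, this is a linear equivalence. So $C_0$ is a Halphen curve, which we have excluded.

For the last assertion, recall that curves of genus $g\geq2$ are not Halphen curves. The numbers $6\mu$ and $2c$ are bounded nonnegative integers. If $S_0=\Ff_n$, then $C_0\cdot\Sigma\geq0$ and \eqref{eq:mu-c} give
\begin{equation}\label{eq:n}
 \mu n\leq c+2\mu.
\end{equation}
Thus there are finitely many possibilities for $S_0$ and the class of $C_0$. The sequence $(m_j)$ is then bounded by the arithmetic genus of $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Assume that $C$ is not a Halphen curve. By Lemma~\ref{lem:standard}, we may assume that $(S,C)$ is Cremona equivalent to a standard pair $(S_0,C_0)$. Put $W\coloneqq3e(S,C)+5$. By \eqref{eq:euler}, we have $W\geq8$ and $W\geq g$. By \eqref{eq:z-volume} and Proposition~\ref{prop:volume}, we have $W\geq z+2$. So Proposition~\ref{prop:bounded} applies.

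If $S_0=\Pp^2$, then $\cdeg(S,C)\leq3\mu$. Suppose that $S_0=\Ff_n$. The complement of $\Sigma\cup F$ is an affine plane which meets $C_0$. It has coordinates $u,v$ with polar divisors $F$ and $\Sigma+nF$. The birational map $(1:u:v)$ to $\Pp^2$ does not contract $C_0$, and it is given by a subsystem of $|\Sigma+(n+1)F|$. By \eqref{eq:mu-c} and \eqref{eq:n},
\[
 \cdeg(S,C)\leq C_0\cdot\bigl(\Sigma+(n+1)F\bigr)=c+4\mu+\mu n\leq2c+6\mu.
\]
In both cases,
\[
 \cdeg(S,C)\leq2c+6\nu+6\leq48W^2+5W+6\leq50W^2.\qedhere
\]
\end{proof}

\begin{remark}\label{rmk:halphen}
For every $m\geq2$, there is a Halphen surface of index $m$, that is, a rational surface $Y$ with $K_Y^2=0$ on which $|-mK_Y|$ is a pencil of elliptic curves. A smooth member $C$ has $e(Y,C)=12$. The class $C+mK_Y$ is zero, hence pseudo-effective, and this property is a Cremona invariant by Section~\ref{sec:preliminaries}. Pushing it forward to any plane model gives $\cdeg(Y,C)\geq3m$. So the exception in Theorem~\ref{thm:bounded} is necessary.
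\end{remark}

\section{Moduli of curves on rational surfaces}\label{sec:moduli}

\subsection{The number of moduli of a type}

Fix a type of standard pairs with $g\geq2$ and $\mu>1$. Let $M\subset\MM_g$ be the closure of the set of normalizations of the curves of this type. We obtain one bound on $\dim M$ for each choice of how many singular points to blow up.

\begin{lemma}\label{lem:dimension}
For $0\leq s\leq r$, put $\delta_s\coloneqq k\mu+2c-\sum_{j\leq s}m_j$. Then
\[
 \dim M\leq2(s-k)+10+\max\{g,\ g-1+\delta_s\}.
\]
\end{lemma}

\begin{proof}
Sequences of $s$ point blow-ups of $S_0$ are parametrized by a smooth projective variety $B$ of dimension $2s$, which carries a family $\mathcal Y\to B$ of the resulting surfaces. In the relative Hilbert scheme, consider the integral curves of geometric genus $g$ whose class is the pullback of $[C_0]$ minus $\sum_{j\leq s}m_jE_j$. They form a constructible subset of a scheme of finite type, and they have anticanonical degree $\delta_s$. Let $V\subset|C_0|$ be the constructible set of their images in $S_0$. It contains every curve of the given type. Applying \eqref{eq:equigeneric} to each fiber of $\mathcal Y\to B$, we get
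\[
 \dim V\leq2s+\max\{g,\ g-1+\delta_s\}.
\]

The group $G\coloneqq\Aut^0(S_0)$ acts on $V$. Its dimension is $8$ for $\Pp^2$ and at least $6$ for $\Ff_n$, so $\dim G\geq2k-10$. We claim that all stabilizers are finite. The identity component of the stabilizer of a curve $C\in V$ fixes $C$ pointwise, because $g\geq2$. An automorphism of $\Pp^2$ which fixes pointwise an integral curve other than a line is the identity. On $\Ff_n$, the curve $C$ meets a general fiber in $2\mu\geq3$ points, so an element of $G$ fixing $C$ pointwise is again the identity. This proves the claim.

There is a finite stratification of $V$ such that the normalizations form a smooth family over each stratum. Thus the map $V\to\MM_g$ is a morphism on each stratum. It is constant on $G$-orbits, so each of its nonempty fibers has dimension at least $2k-10$. Hence $\dim M\leq\dim V-(2k-10)$.
\end{proof}

If $s$ is small compared with $\dim M$, then Lemma~\ref{lem:dimension} forces $\delta_s$ to be large. This limits the sum of the $s$ largest multiplicities, and it leads to a lower bound on $z$.

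\begin{proposition}\label{prop:moduli}
Let $\ell\geq0$ be an integer such that $g+2\ell+10<\dim M$, and put
\[
 \eta\coloneqq\dim M-g-\ell-9.
\]
Then one of the following holds:
\begin{enumerate}
\item $z\geq\nu\eta$ and $w\leq-\eta$;
\item $z+tw\geq\nu(\eta+t\ell)$ for some integer $t\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[
 s\coloneqq\min\{k+\ell,r\},\qquad A\coloneqq k\nu+2c,\qquad Q\coloneqq\sum_{j\leq s}x_j.
\]
Since $2(s-k)+10+g<\dim M$, Lemma~\ref{lem:dimension} gives
\[
 \dim M\leq2(s-k)+g+9+\delta_s.
\]
We have $\delta_s=A-Q-(s-k)$ and $s-k\leq\ell$. Therefore
\begin{equation}\label{eq:A-Q}
 A-Q\geq\eta.
\end{equation}
In this notation, \eqref{eq:z} and \eqref{eq:w} read
\begin{equation}\label{eq:zw-A}
 z=\nu A+2c\nu-\sum_jx_j^2,\qquad\sum_jx_j=A+w.
\end{equation}

Suppose that $r\leq k+\ell$. Then $Q=A+w$, so $w\leq-\eta$ by \eqref{eq:A-Q}. Moreover, $\sum_jx_j^2\leq\nu Q$, and hence $z\geq\nu(A-Q)\geq\nu\eta$. This is case (1).

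Suppose that $r>k+\ell$, so that $s=k+\ell$. Put $t\coloneqq x_{s+1}$; then $1\leq t\leq\nu$. For $j>s$, we have $x_j^2\leq tx_j$. For $j\leq s$, the inequality $(x_j-t)(\nu-x_j)\geq0$ gives
\[
 x_j^2\leq(\nu+t)x_j-\nu t.
\]
Summing over all $j$, we obtain
\[
 \sum_jx_j^2\leq\nu Q+t(A+w)-s\nu t.
\]
By \eqref{eq:zw-A} and \eqref{eq:A-Q},
\begin{align*}
 z+tw&\geq\nu(A-Q)+2c\nu-tA+s\nu t\\
 &=\nu(A-Q)+\ell\nu t+2c(\nu-t)\\
 &\geq\nu(\eta+t\ell).
\end{align*}
This is case (2).
\end{proof}

\subsection{General curves}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $g\geq12$, and put
\[
 \nu_0\coloneqq\frac{2g-3}{9},\qquad z_0\coloneqq\nu_0(g-6)+g-1=\frac{2g^2-6g+9}{9}.
\]
We first show that $z\geq z_0$ for every type whose curves are Zariski dense in $\MM_g$.

Some curve of such a type satisfies Theorem~\ref{thm:brill-noether}. If $S_0=\Pp^2$, then $3\mu\geq2g/3+2$, which says that $\nu\geq\nu_0$. If $S_0=\Ff_n$, then $2\mu\geq g/2+1$, so $\nu\geq(g-2)/4\geq\nu_0$. In particular, $\mu>1$. We apply Proposition~\ref{prop:moduli} with
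\[
 \dim M=3g-3,\qquad\ell=g-7,\qquad\eta=g-5.
\]

In case (1), equation \eqref{eq:adjunction} gives
\[
 \nu_0(g-5)\leq z=w+2g-2\leq g+3.
\]
This implies $g^2-11g-6\leq0$, which is false for $g\geq12$. Hence case (2) holds. Substituting $w=z-2g+2$, we get
\[
 (1+t)z\geq\alpha+t\beta,\qquad\text{where}\quad\alpha\coloneqq\nu_0(g-5),\quad\beta\coloneqq\nu_0(g-7)+2g-2.
\]
Since $\beta\geq\alpha$ and $t\geq1$, it follows that
\[
 z\geq\frac{\alpha+\beta}{2}=z_0.
\]

By Proposition~\ref{prop:bounded}, only finitely many types of genus $g$ have $z<z_0$. By what we have just shown, the curves of each of these types lie in a proper closed subset of $\MM_g$. Let $U_g$ be the complement of the union of these subsets.

Now let $(S,C)$ be a pair such that the normalization of $C$ belongs to $U_g$. By Lemma~\ref{lem:standard}, it is Cremona equivalent to a standard pair, and this standard pair has $z\geq z_0$. Proposition~\ref{prop:volume} and \eqref{eq:z-volume} give
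\[
 3e(S,C)\geq\vol(S,C)\geq z\geq z_0.\qedhere
\]
\end{proof}

\begin{remark}\label{rmk:sharp}
Let $g\geq12$ be divisible by $3$. A general curve of genus $g$ has a nodal plane model $C$ of degree $d=2g/3+2$; see \cite{EH83}. It has $N=(2g^2-6g)/9$ nodes. The pair $(\Pp^2,C)$ is standard, and
\[
 z=(d-3)^2-N=z_0,\qquad e(\Pp^2,C)=1+2g+N=z_0+2g.
\]
Moreover, $K_X+\Gamma$ is nef. Indeed, an integral curve on which it is negative would be a $(-1)$-curve disjoint from $\Gamma$. By \eqref{eq:effective} this curve would be one of the $E_j$, whereas $\Gamma\cdot E_j=2$. Thus $\vol(\Pp^2,C)=z_0$. So the bound on the volume in Theorem~\ref{thm:general} is attained, and the bound on the Euler number is asymptotically within a factor of $3$ of the optimal one.
\end{remark}

\section{Curves with no injective morphism to the plane}\label{sec:injective}

Let $\Gamma$ be a smooth projective curve of genus $g\geq2$, and let $\Gamma\to\Pp^2$ be an injective morphism with image $C$. In characteristic zero, $\Gamma\to C$ is birational, so it is the normalization, and every point of $C$ has one branch. By \eqref{eq:euler},
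\begin{equation}\label{eq:cuspidal}
 e(\Pp^2,C)=2g+1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
Suppose that $g\geq12$ and $[\Gamma]\in\II_g\cap U_g$. By Theorem~\ref{thm:general} and \eqref{eq:cuspidal},
\[
 27(2g+1)\geq2g^2-6g+9,
\]
that is, $g^2-30g-9\leq0$. Hence $g\leq30$. This proves the first assertion.

A hyperelliptic curve of genus $g$ has a smooth affine model $y^2=f(x)$ with $\deg f=2g+1$. This model has a single place at infinity, so the induced morphism to $\Pp^2$ is injective. Therefore $\dim\overline{\II}_g\geq2g-1$.

For the upper bound, let $[\Gamma]\in\II_g$, and choose a standard pair Cremona equivalent to $(\Pp^2,C)$. By Proposition~\ref{prop:volume}, \eqref{eq:z-volume} and \eqref{eq:cuspidal}, it satisfies
\begin{equation}\label{eq:z-cuspidal}
 z\leq6g+3.
\end{equation}
By Proposition~\ref{prop:bounded}, only finitely many types occur. It suffices to bound the number of moduli of each.

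Suppose that $\nu<12$. Then either $C_0$ is a plane curve of degree at most $38$, or $C_0\cdot F\leq25$. In both cases $\Gamma$ has a map to $\Pp^1$ of degree at most $37$. Such a map has at most $2g+72$ branch points, and these determine $\Gamma$ up to finitely many choices. Taking $\Aut(\Pp^1)$ into account, these curves have at most $2g+69$ moduli.

Suppose that $\nu\geq12$. We claim that $\dim M\leq2g+12$. If not, put $\ell\coloneqq\lceil(g+1)/2\rceil$. Then
\[
 g+2\ell+10\leq2g+12<\dim M,\qquad\eta\geq g+4-\ell\geq\ell.
\]
Since $w\leq z$ by \eqref{eq:adjunction}, each case of Proposition~\ref{prop:moduli} gives
\[
 z\geq\nu\ell\geq6g+6.
\]
This contradicts \eqref{eq:z-cuspidal}. Hence $\dim\overline{\II}_g\leq2g+69$.
\end{proof}

\begin{remark}
The plane enters the first assertion only through its Picard number. By Theorem~\ref{thm:general} and \eqref{eq:euler}, if a curve in $U_g$ admits an injective morphism to a smooth projective rational surface $S$, then
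\[
 \rho(S)\geq\frac{2g^2-60g+9}{27}.
\]
\end{remark}

\end{document}
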